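\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{algo}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
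\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

\begin{document}

\title[Degree bound for the differential Galois group]{Degree bound for the Galois group of a linear differential equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hrushovski's algorithm finds the Galois group of a linear differential equation by computing a larger group of bounded degree and then cutting it down. Amzallag, Minchenko, and Pogudin gave a single-exponential degree bound for the larger group. For the cost of the whole computation, Hrushovski conjectured a double-exponential bound.

We prove a single-exponential degree bound for the Galois group itself. For a system of order $n$, degree $d$, and logarithmic height $h$ over a number field of degree $\kappa$, the degree of the group is at most $\exp((2\kappa nd)^c h)$, where $c$ is an effective absolute constant. The ideal of all algebraic relations among the solutions is generated in degrees obeying the same bound. As an application, both the group and the ideal can be computed by solving one linear system, in single-exponential time and polynomial space. This improves on the conjectured complexity by one exponential. The degree bound and the time bound are optimal up to the polynomial in the exponent.
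\end{abstract}

\maketitle

\section{Introduction}

\subsection{Algebraic relations among solutions}
Let $K$ be a number field, and consider a system of linear differential equations
\begin{equation}\label{eq:system}
q(x)\,Y' = A(x)\,Y, \qquad q\in K[x]\setminus\{0\},\quad A\in\Mat_n(K[x]).
\end{equation}
Its differential Galois group $G$ is a linear algebraic group that describes the algebraic relations among the solutions~\cite{PS}. For instance, all solutions are algebraic exactly when $G$ is finite, and they are all Liouvillian exactly when the identity component $G^\circ$ is solvable. Deciding the first of these properties is a problem that goes back to Fuchs; see~\cite{BSS} for its history.

Relations of a given degree can be searched for with undetermined coefficients. To turn this search into an algorithm for $G$, one must know at which degree to stop. This degree cannot be bounded in terms of $n$ and the degrees of $q$ and $A$ (Example~\ref{ex:roots}). It depends on arithmetic data, such as orders of torsion points on the Jacobians of curves that are not visible in~\eqref{eq:system}.

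\subsection{Hrushovski's algorithm}
Compoint and Singer~\cite{CS} showed how to compute $G$ when it is reductive, and Hrushovski~\cite{Hr} solved the general problem. (For a numerical approach, see~\cite{vdH}.) In the presentation of Feng~\cite{Feng}, Hrushovski's algorithm has three stages.
\begin{enumerate}[label=\textbf{(S\arabic*)}]
\item\label{s1} Use relations whose degree is bounded in terms of $n$ to find a group $H\supset G$ that differs from $G$ only by a torus and a finite group.
\item\label{s2} Determine the toric part by finding the multiplicative relations among certain exponentials of integrals of algebraic functions.
\item\label{s3} Determine the finite part.
\end{enumerate}
Hrushovski conjectured that the total cost is at most double-exponential (\cite[Remark~4.4]{Hr}; see also~\cite[Section~1.2]{AMP}).

Quantitative work has concentrated on~\ref{s1}. The degree needed there was bounded by Feng~\cite{Feng}, then by Sun~\cite{Sun}, and then by Amzallag, Minchenko, and Pogudin~\cite{AMP}, whose toric envelopes give the bound $(4n)^{3n^2}$. These results concern the degree in the solutions. The degree in $x$ depends on the generalized local exponents~\cite{BB,BRS}, and the estimates for these in~\cite{Gr,BCY} are at least double-exponential in $n$. Stage~\ref{s2} was made effective in~\cite{CS} by means of linear relations in Jacobians (see also~\cite{Ma,Ber}), but the curve involved may have exponentially large genus. We are not aware of a published double-exponential bound for the whole computation or for the degree of $G$; compare~\cite[Section~1]{BSS}.

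\subsection{Summary of the main results}
Let $\kappa=[K:\Q]$, let $d$ bound the degrees of $q$ and $A$, and let $h$ bound the logarithmic height of their coefficients. Theorem~\ref{thm:degree} states that
\begin{equation}\label{eq:bound}
\deg G\le \exp\bigl((2\kappa nd)^c\,h\bigr)
\end{equation}
for an absolute constant $c$, and that the same bound holds for the degrees of generators of the ideal of all relations. No hypothesis is made on the group or on the singularities. The bound is single-exponential in the bit size of~\eqref{eq:system}, and for fixed $\kappa,n,d$ it is polynomial in the multiplicative height.

It follows that stage~\ref{s1}, run with the bound~\eqref{eq:bound}, already returns $G$, so that~\ref{s2} and~\ref{s3} can be omitted. The resulting algorithm uses single-exponential time and polynomial space (Theorem~\ref{thm:algorithm}). Exponential time is unavoidable if equations for $G$ are to be written down (Remark~\ref{rem:optimal}).

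\subsection{Outline of the approach}
The proof of~\eqref{eq:bound} has four parts.

\step{Relations of a given degree.} We bound the generalized exponents by a single exponential (Section~\ref{sub:local}). This controls the degrees in $x$ and the heights of the relations (Section~\ref{sub:relations}).

\step{Reduction to small curves.} The theorem of~\cite{AMP} reduces the problem to a lattice of multiplicative relations among at most $n$ functions (Section~\ref{sub:envelope}). Their logarithmic derivatives live on a cover of the line of degree up to $n!$. An orthogonal projection shows that covers of degree at most $n$ suffice to span the lattice (Section~\ref{sec:pf1}).

\step{Divisors.} On such a cover, a multiplicative relation yields a linear relation in the Jacobian. We estimate the Faltings height and the N\'eron--Tate heights involved, and apply theorems of Masser, Bosser--Gaudron, and Gaudron--R\'emond (Section~\ref{sub:jacobian}).

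\step{Holomorphic differentials.} It remains to impose the vanishing of a holomorphic differential. Tracking heights through the construction of this differential would cost a second exponential. We bound it instead at every place, using the radii of convergence and the monodromy of the original system (Section~\ref{sub:exp}).

\subsection{Structure of the paper}
Definitions and examples are in Section~\ref{sec:prelim}, and the main theorems are in Section~\ref{sec:main}. Section~\ref{sec:appl} gives the algorithm and two further consequences. The proofs occupy Sections~\ref{sec:ingr}, \ref{sec:pf1}, and~\ref{sec:pf2}.

\section{Preliminaries}\label{sec:prelim}

We write $C$ for the field of algebraic numbers in $\mathbb{C}$. After replacing $x$ by $x+j$ for an integer $0\le j\le \deg q$, we assume that $q(0)\neq0$. Then~\eqref{eq:system} has a unique solution $F\in\GL_n(K[[x]])$ with $F(0)=I$. The letter $Y$ also denotes an $n\times n$ matrix of indeterminates.

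\begin{definition}
Let $E\subset C((x))$ be the field generated over $C(x)$ by the entries of $F$. Every differential automorphism of $E$ over $C(x)$ sends $F$ to $Fg$ for some $g\in\GL_n(C)$. These matrices $g$ form the \emph{Galois group} $G$ of~\eqref{eq:system}.
\end{definition}

\begin{definition}
A \emph{relation} is a polynomial $P\in C[x,Y]$ with $P(x,F)=0$. The irreducible variety $Z\subset\mathbb{A}^{1+n^2}$ defined by all relations is the \emph{graph closure} of $F$. The ideal that they generate in $C(x)[Y,1/\det Y]$ is the \emph{Picard--Vessiot ideal}.
\end{definition}

The degree of a locally closed subset of an affine space is the sum of the degrees of the irreducible components of its closure. We use three facts from~\cite{He}. A closed set of degree $D$ can be defined by equations of degree at most $D$. A subset of $\mathbb{A}^N$ defined by equations of degree at most $D$ has degree at most $D^N$. Linear maps do not increase the degree.

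\begin{definition}
The \emph{height} of a finite tuple $\mathbf a=(a_i)$ in a number field $L$ is
\[
\Ht(\mathbf a)=\sum_v \frac{[L_v:\Q_v]}{[L:\Q]}\,\log\max\bigl(1,\max_i|a_i|_v\bigr),
\]
where $v$ runs over the places of $L$ and $|\cdot|_v$ extends a standard absolute value of $\Q$. The height of a polynomial or a matrix is that of the tuple of its coefficients.
\end{definition}

For algorithms, $K$ is given by the minimal polynomial of a generator, its elements are written in the power basis, polynomials are dense, and integers are binary. The \emph{size} $s$ of~\eqref{eq:system} is the length of this description.

\begin{example}\label{ex:roots}
The group of $N(1+x)y'=y$ consists of the $N$-th roots of unity. The group of $Y'=\diag(1,N)Y$ is the connected group $\{\diag(\lambda,\lambda^N)\}$. Both groups have degree $N$, while both systems have size $O(\log N)$.
\end{example}

\begin{example}\label{ex:factorial}
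Consider $y_1'=y_1+y_2$, $(1+x)y_2'=Ny_2$. Put $p(x)=\sum_{j=0}^N \frac{N!}{j!}(1+x)^j$ and $b=p(0)$. Then
\[
F=\begin{pmatrix} e^x & be^x-p(x)\\ 0&(1+x)^N\end{pmatrix},\qquad
G=\left\{\begin{pmatrix}\lambda& b(\lambda-1)\\0&1\end{pmatrix} \;\middle|\; \lambda\in C^*\right\}.
\]
Any system of equations over $\Z$ defining $G$ contains one whose restriction to the plane $Y_{21}=0$, $Y_{22}=1$ is a nonzero multiple of $bY_{11}-Y_{12}-b$. By Gauss's lemma, this restriction has a nonzero coefficient divisible by $b\ge N!$. So the equations take at least $\log_2 N!$ bits, even if they are written sparsely.
\end{example}

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:degree}
There is an effectively computable absolute constant $c$ with the following property. Suppose that $[K:\Q]=\kappa$, that $q$ and $A$ have degrees at most $d\ge1$, and that the tuple of their coefficients has height at most $h\ge1$. Put
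\[
\Delta=\exp\bigl((2\kappa nd)^c\,h\bigr).
\]
Then $\deg G\le\Delta$ and $\deg Z\le\Delta$. Moreover, there are relations in $K[x,Y]$ of total degree and height at most $\Delta$ that generate the Picard--Vessiot ideal and whose values at $x=0$ generate the ideal of $G$ in $C[Y,1/\det Y]$.
\end{theorem}

\begin{theorem}\label{thm:algorithm}
Given a system~\eqref{eq:system} of size $s$, generators of the ideal of $G$ and of the Picard--Vessiot ideal can be computed deterministically in time $2^{s^{O(1)}}$ and work space $s^{O(1)}$. Within the same bounds one can compute $\Lie G$ and the dimension of the space of algebraic solutions, and decide whether all solutions are Liouvillian.
\end{theorem}

\begin{remark}\label{rem:optimal}
In Example~\ref{ex:roots} the degree of $G$ is $2^{\Omega(s)}$, and in Example~\ref{ex:factorial} the length of the output is $2^{\Omega(s)}$. Thus only the polynomial in the exponent can be improved in the degree bound and in the time needed to write down equations. We have not calculated $c$, and we do not claim that the algorithm is practical.
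\end{remark}

\section{Application to Hrushovski's algorithm}\label{sec:appl}

With Theorem~\ref{thm:degree} at hand, Hrushovski's algorithm reduces to a single Hermite--Pad\'e approximation problem.

\begin{algo}\label{alg}
The input is a system~\eqref{eq:system} with $q(0)\ne0$.
\begin{enumerate}
\item Take an integer $D\ge\Delta$, and set $N=\binom{n^2+D}{n^2}$ and $M=N(D+Nd)$.
\item Compute $F$ modulo $x^{M+1}$.
\item Compute a spanning set $P_1,\dots,P_r$ of the space of $P\in K[x,Y]$ of total degree at most $D$ such that $P(x,F)\equiv0 \pmod{x^{M+1}}$.
\item Return the $P_i$ as generators of the Picard--Vessiot ideal, and the $P_i(0,Y)$ as generators of the ideal of $G$.
\end{enumerate}
\end{algo}

The algorithm needs no factorization, no Gr\"obner bases, and no extension of $K$. Curves and Jacobians appear only in the proof of its correctness.

The degree bound also applies to individual solutions. In the next statement we allow $q(0)=0$, since the effect of a shift of $x$ is absorbed by increasing $c$.

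\begin{corollary}
Let $y=(y_1,\dots,y_n)^T$ be a local analytic solution of~\eqref{eq:system}.
\begin{enumerate}
\item The Zariski closure of the graph of $y$ has degree at most $\Delta$. If some $y_i$ is algebraic, then its minimal polynomial has total degree at most $\Delta$.
\item If the $y_i$ are $E$-functions and $\beta\in C$ satisfies $\beta q(\beta)\neq0$, then the smallest variety defined over $C$ that contains $y(\beta)$ has degree at most $\Delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
The solution $y$ is a continuation of $Fu$ for some $u\in\mathbb{C}^n$. So the graph closures of $y$ and $y_i$ are closures of linear images of $Z$, which proves (1). In (2), Beukers' theorem~\cite{Beu} says that every algebraic relation over $C$ among the $y_i(\beta)$ is the specialization of a relation over $C[x]$ among the $y_i$. Hence the variety in question is a hyperplane section of the graph closure of $y$.
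\end{proof}

\section{Proof ingredients}\label{sec:ingr}

\begin{notation}
We keep the hypotheses of Theorem~\ref{thm:degree}.
\begin{itemize}[leftmargin=6mm]
\item Put $\sigma=2\kappa nd$. A quantity is \emph{polynomially bounded} if it is at most $\sigma^{c}$, \emph{small} if it is at most $\sigma^{c}h$, and \emph{moderate} if it is at most $\exp(\sigma^{c}h)$. Here $c$ is an effective constant, which in each statement depends only on the constants implicit in the hypotheses. A moderate number raised to a polynomially bounded power is moderate. A moderate integer has small height.
\item A subgroup of $\Z^m$ is a \emph{moderate lattice} if its $\Q$-span is spanned by those of its elements whose entries have moderate absolute value.
\item $S\subset\mathbb{P}^1(C)$ consists of $\infty$ and the roots of $q$.
\item At a point $\alpha\in\mathbb{P}^1(C)$ we use the parameter $t=x-\alpha$ (or $t=1/x$ if $\alpha=\infty$), the derivation $\theta=t\,d/dt$, and the $t$-adic valuation $\val$. The valuation of a matrix is the least valuation of an entry.
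\item $\mathcal U$ is the universal ring of formal solutions~\cite[Section~3.2]{PS}. It is spanned over $C[[t]]$ by the symbols $\Exp(\varphi)\,t^{\varepsilon}(\log t)^i$. Here $\varepsilon\in C$, $\varphi$ is a linear combination of negative rational powers of $t$, and $\theta\Exp(\varphi)=\varphi\Exp(\varphi)$. For $u\in\mathcal U$, we write $\ord u$ for the least real part of an exponent of $t$ in $u$. Thus $\ord(uu')\ge\ord u+\ord u'$.
\item $R=C[x,1/q,F,1/\det F]\subset C[[x]]$.
\item $I_D$ is the space of polynomials in $C[Y]$ of degree at most $D$ vanishing on $G$.
\end{itemize}
\end{notation}

\subsection{Auxiliary lemmas}
We use the following properties of heights without further comment~\cite[Chapter~1]{BG}.
\begin{itemize}[leftmargin=6mm]
\item The height is Galois invariant and subadditive under concatenation of tuples, and $\Ht(1/a)=\Ht(a)$.
\item Take any finite family of polynomials over $\Z$, each of degree at most $k$ and with sum of absolute values of coefficients at most $\ell$. The tuple of their values at $\mathbf a$ has height at most $k\Ht(\mathbf a)+\log\ell$.
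\item A root of a nonzero polynomial $f$ has height at most $\Ht(f)+\log2$.
\item If $a\neq0$ has degree $m$ over $\Q$, then $\bigl|\log|a|\bigr|\le m\Ht(a)$.
\end{itemize}

\begin{lemma}\label{lem:cramer}
Let a matrix over a number field $L$ have $N$ columns and entries of height at most $b$. Then its kernel has a basis over $L$, and the space of rational vectors in its kernel has a basis of integer vectors, both of height at most $(2N)^{O(1)}(1+b)$.
\end{lemma}

\begin{proof}
The entries of the reduced echelon basis of the kernel are ratios of minors of order at most $N$. This proves the first assertion. For the second, add all Galois conjugates of the rows. The new kernel has the same rational vectors and is Galois stable, so its reduced echelon basis is rational. Now clear denominators.
\end{proof}

\begin{corollary}\label{cor:kernel}
Let $\Lambda\subset\Z^m$ be a moderate lattice, with $m$ polynomially bounded. If a homomorphism $\Lambda\to C^N$ sends moderate vectors to vectors whose entries have small height, then its kernel is a moderate lattice.
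\end{corollary}

\begin{proof}
Apply the second assertion of Lemma~\ref{lem:cramer} to the images of a maximal independent set of moderate vectors of $\Lambda$.
\end{proof}

The field $E$ is a Picard--Vessiot extension of $C(x)$. Besides the Galois correspondence~\cite[Chapter~1]{PS}, we need the following.

\begin{lemma}\label{lem:PV}
\begin{enumerate}
\item The ring $R$ has no differential ideals other than $0$ and $R$.
\item Let $\mathcal F\subset E$ be finite over $C(x)$. Any $C(x)$-embedding of $\mathcal F$ into the Puiseux series at $\alpha$ extends to a differential embedding of $E$ into the fraction field of $\mathcal U$. The image of $F$ has entries in $\mathcal U$, and in $C[[t]]$ if $\alpha\notin S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Picard--Vessiot ring $C(x)R$ is a simple differential ring. So a nonzero differential ideal of $R$ contains a nonzero element of $C[x]$, and hence contains $1$. The ring $\mathcal U$ contains a fundamental matrix, and its fraction field has constants $C$. So (2) follows from the uniqueness of Picard--Vessiot extensions over $\mathcal F$.
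\end{proof}

\subsection{Bound for local exponents}\label{sub:local}
At $\alpha\in S$ the system takes the form $\theta Y=BY$ with $\val B\ge-(d+1)$. By the formal classification~\cite[Theorem~3.1]{PS}, over a ramified extension it splits canonically into blocks, each of which is a regular singular system twisted by some $\Exp(\varphi)$. These $\varphi$ are the \emph{exponential parts}. There are at most $n$ of them, and they are permuted by the Galois actions on the roots of $t$ and on the coefficients. So each $\varphi$ is a polynomial in $t^{-1/r}$ for some $r\le n$, and its coefficients generate a field of degree at most $n$ over $K(\alpha)$ (over $K$ if $\alpha=\infty$).

Over a ramified extension the system has a complete flag of subsystems. A basis of the standard lattice adapted to this flag makes $B$ triangular and preserves the lower bound for $\val B$. The polar parts of the diagonal entries are then the exponential parts. In particular, $\val\varphi\ge-(d+1)$.

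Computing $\varphi$ term by term may multiply the height at every step. To avoid this, we split off its block at once by an approximate version of the eigenring method~\cite{Si}.

\begin{lemma}\label{lem:exp_parts}
The coefficients of every exponential part have small height.
\end{lemma}

\begin{proof}
After replacing $t$ by $t^r$, we may assume that $\varphi\in C[1/t]$ and $\val B\ge-k$, where $k=n(d+1)$. Write $C((t))^n=M_1\oplus M_2$, where $M_1$ is the block of $\varphi$ and $M_2$ is the sum of the other blocks. Let $\Pi$ be the projector onto $M_1$. With $\nabla P=\theta P-BP+PB$, we have $\nabla\Pi=0$. Put $\nu=(n^2+1)k$. If $M_2=0$, then $\Pi=I$ and we pass directly to the last paragraph of the proof.

\step{Claim 1.} \emph{Let $B_1,B_2$ be matrices of systems of order at most $n$ with no common exponential part, and let $\val B_i\ge-k$. Then every matrix $X$ of the appropriate shape satisfies $\val X\ge\val(\theta X-B_1X+XB_2)-n^2k$.}

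Make $B_1$ and $B_2$ triangular as above; this does not change the two valuations. The operator acting on $X$ becomes triangular of order at most $n^2$. Its off-diagonal entries have valuation at least $-k$, and its diagonal entries are $\theta-u$ with $\val u<0$. Since $\val f\ge\val(\theta f-uf)$, back substitution proves the claim.

\step{Claim 2.} \emph{There is a gauge transformation $T$ taking $B$ to a matrix $\diag(B_1,B_2)$ of valuation at least $-k$, such that $\Pi=T\diag(I,0)T^{-1}$ and each of $T$, $T^{-1}$, $\Pi$ has valuation at least $-\nu$.}

Choose $T_0\in\GL_n(C[[t]])$ whose first columns span $M_1$. It takes $B$ to a matrix $\left(\begin{smallmatrix}B_1&B_{12}\\0&B_2\end{smallmatrix}\right)$ of valuation at least $-k$. In the new basis, $M_2$ is spanned by the columns of $\left(\begin{smallmatrix}X\\ I\end{smallmatrix}\right)$, where $\theta X-B_1X+XB_2=B_{12}$. Claim~1 gives $\val X\ge-\nu$. Take $T=T_0\left(\begin{smallmatrix}I&X\\0&I\end{smallmatrix}\right)$.

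\step{Claim 3.} \emph{The coefficients of $\Pi$ modulo $t^{3n\nu}$ have small height.}

Put $N=11n\nu$ and
\[
V=\Bigl\{P=\sum_{-\nu\le j<N+k}P_jt^j \;\Big|\; P_j\in\Mat_n(C),\ \val\nabla P\ge N\Bigr\}.
\]
This space contains the truncation $\Pi_0$ of $\Pi$. By Lemma~\ref{lem:cramer}, it has a basis of small height.

For $P\in V$, let $P_{ij}$ ($i,j\in\{1,2\}$) be the blocks of $T^{-1}PT$. They satisfy
\[
\val P_{ij}\ge-3\nu,\qquad \val(\theta P_{ij}-B_iP_{ij}+P_{ij}B_j)\ge N-2\nu.
\]
By Claim~1, $P_{12}$ and $P_{21}$ have valuation at least $N-3\nu$. For $1\le j\le n$, the series
\[
\theta\tr P_{ii}^j=j\tr\bigl(P_{ii}^{j-1}(\theta P_{ii}-B_iP_{ii}+P_{ii}B_i)\bigr)
\]
has valuation at least $N-3n\nu$. By Newton's identities, the characteristic polynomial of $P_{ii}$ is congruent modulo $t^{N-3n\nu}$ to a polynomial $\chi_i\in C[\lambda]$. That of $P$ is congruent to $\chi_1\chi_2$.

The resultant of $\chi_1$ and $\chi_2$ is a polynomial function on $V$ of degree at most $n^2$. It does not vanish at $\Pi_0$, where $\chi_1$ and $\chi_2$ are powers of $\lambda-1$ and $\lambda$. So it is nonzero at some combination $P$ of our basis with coefficients in $\{0,\dots,n^2\}$. Fix this $P$. Then $\chi_1\chi_2$ has small height, and hence so do its roots, $\chi_1$, and $\chi_2$. By Lemma~\ref{lem:cramer}, so does the polynomial $f$ of degree less than $n$ with $f\equiv1\pmod{\chi_1}$ and $f\equiv0\pmod{\chi_2}$.

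The Cayley--Hamilton theorem and the estimates above show that the matrix $f(T^{-1}PT)-\diag(I,0)$ has valuation at least $N-6n\nu$. Therefore $\val(f(P)-\Pi)\ge N-8n\nu=3n\nu$. Since $f(P)$ has small height, the claim follows.

\medskip
Let $m=\dim M_1$. The principal $m\times m$ minors of $\Pi$ add up to $1$, so $\val\det\Pi_{JJ}\le0$ for some index set $J$. The columns of $\Pi$ indexed by $J$ form a basis $W$ of $M_1$. In this basis the system on $M_1$ has matrix $\Pi_{JJ}^{-1}(BW-\theta W)_J$, where the subscript selects the rows in $J$. The polar part of its trace is $m\varphi$. This trace is the quotient of a series of valuation at least $-n\nu-k$ by $\det\Pi_{JJ}$. So its polar part is obtained from $B$ and from $\Pi$ modulo $t^{3n\nu}$ by solving a triangular linear system of polynomially bounded size and small height.
\end{proof}

\begin{lemma}\label{lem:exponents}
For each $\alpha\in S$ there is a finite set $\mathcal E_\alpha\subset C$ of numbers of small height and moderate absolute value with the following property. If a term $\Exp(\varphi)t^{\varepsilon}(\log t)^i$ occurs in a solution of~\eqref{eq:system} over $\mathcal U$, then $\varphi$ is an exponential part and $\varepsilon\in\mathcal E_\alpha+\frac1{n!}\Z_{\ge0}$.
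\end{lemma}

\begin{proof}
Fix a coordinate $y$ of the unknown vector. Express $y,\theta y,\dots,\theta^ny$ as linear forms in all the coordinates and apply Cramer's rule. This gives a nonzero operator $\mathcal L(t,\theta)$ of order at most $n$ that annihilates $y$ for every solution. Its coefficients are polynomials in $t$ of polynomially bounded degree and small height.

For an exponential part $\varphi$, write $\mathcal L(t,\theta+\varphi)=\sum_b t^bf_b(\theta)$ with $b\in\frac1{n!}\Z$, and let $f$ be the nonzero $f_b$ of least index. By Lemma~\ref{lem:exp_parts}, the roots of $f$ have small height. They have polynomially bounded degree over $\Q$, hence moderate absolute value. Let $\mathcal E_\alpha$ be the set of all these roots, for all $y$ and $\varphi$.

The terms of $y$ with a given $\varphi$ and a given class of $\varepsilon$ modulo $\frac1{n!}\Z$ form a solution of $\mathcal L$. If $\varepsilon$ is the lowest exponent among them, then $f(\theta)$ kills $t^\varepsilon p(\log t)$ for some polynomial $p\ne0$. Hence $f(\varepsilon)=0$.
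\end{proof}

\subsection{Bounds for relations of a given degree}\label{sub:relations}
The arguments of this subsection are versions of the Fuchs relation and of Shidlovskii's lemma; compare~\cite{BB,BRS}.

Fix $D\ge1$. Let $\mu(Y)$ be the column of all $N=\binom{n^2+D}{n^2}$ monomials in $Y$ of degree at most $D$. If $D$ is moderate, then so is $N$. Define a representation $\rho$ of $\GL_n$ by $\mu(gY)=\rho(g)\mu(Y)$, and let $\mathcal W\subset C^N$ be the span of $\mu(G)$. We identify a row vector $\ell$ with the polynomial $\ell\mu(Y)$. Then $I_D$ is the annihilator of $\mathcal W$.

\begin{lemma}\label{lem:x_degree}
Let $D$ be moderate, and let $\mathcal M$ be the $C[[x]]$-module spanned by the polynomials $p(F^{-1}Y)$ with $p\in I_D$. Then $\mathcal M$ contains all relations of degree at most $D$ in $Y$. It has a basis $P_1,\dots,P_r$ consisting of relations of moderate degree in $x$. In particular, the $P_i(0,Y)$ form a basis of $I_D$.
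\end{lemma}

\begin{proof}
Since $\rho(F)$ is invertible over $C[[x]]$, the module $\mathcal M$ is the annihilator of $\rho(F)\mathcal W$ in $C[[x]]^N$. If $\ell$ is a relation, then applying $g\in G$ gives $\ell\rho(F)\mu(g)=0$, so $\ell\in\mathcal M$.

The $E$-span of $\rho(F)\mathcal W$ is stable under $G$, so it is defined over $C(x)$. Let $k=\dim\mathcal W$, and let $w$ be a Pl\"ucker vector of $\mathcal W$. Then
\[
\bigl(\textstyle\bigwedge^k\rho(F)\bigr)w=z\,\mathbf v,
\]
where $z\in E^*$ and $\mathbf v$ is a vector of coprime polynomials in $C[x]$. The group $G$ multiplies $z$ by constants, so $z'/z\in C(x)$.

Expand at $\alpha\in\mathbb{P}^1(C)$ using Lemma~\ref{lem:PV}. The least $\ord$ of an entry of $z\mathbf v$ is $\Re\res_\alpha(dz/z)$ for finite $\alpha$, and $\Re\res_\infty(dz/z)-\deg\mathbf v$ for $\alpha=\infty$. By the residue theorem, these numbers add up to $-\deg\mathbf v$. On the other hand, the entries of $z\mathbf v$ are polynomials of degree at most $ND$ in $F$. So these numbers are nonnegative for $\alpha\notin S$, and at least $-ND\max_{\varepsilon\in\mathcal E_\alpha}|\varepsilon|$ for $\alpha\in S$. By Lemma~\ref{lem:exponents}, $\deg\mathbf v$ is moderate.

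Choose a Pl\"ucker coordinate $v_J$ with $v_J(0)\neq0$. For each $i\notin J$, Cramer's rule gives a row annihilating $\rho(F)\mathcal W$ that is supported on $J\cup\{i\}$ and has $v_J$ in position $i$, its other entries being coordinates of $\mathbf v$ up to sign. These $N-k$ rows are relations and are independent modulo $x$. Hence they form a basis of $\mathcal M$.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $P\in C[x,Y]$ have degree at most $\delta$ in $x$ and at most $D$ in $Y$. If $P(x,F)$ vanishes at $0$ to order greater than $N(\delta+Nd)$, then $P$ is a relation.
\end{lemma}

\begin{proof}
We have $q\,\mu(F)'=A_D\,\mu(F)$ for a polynomial matrix $A_D$ of degree at most $d$. Let $P=\ell_0\mu(Y)$ and $\ell_{j+1}=q\ell_j'+\ell_jA_D$. Then $\deg\ell_j\le\delta+jd$ and $\ell_j\mu(F)=(q\,d/dx)^jP(x,F)$.

Suppose that $P(x,F)\neq0$. Let $\ell_0,\dots,\ell_{k-1}$ be a basis of the $C(x)$-span of all the $\ell_j$, and let the rows of a matrix $Q$ be a $C[x]$-basis of the polynomial vectors in this span. Then $\ell_0,\dots,\ell_{k-1}$ are the rows of $TQ$ for a polynomial matrix $T$. Since $\det T$ divides the maximal minors of $TQ$, its degree is at most $k\delta+dk(k-1)/2$.

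The nonzero vector $u=Q\mu(F)$ satisfies a system $qu'=\widetilde Au$ with polynomial $\widetilde A$. As $q(0)\ne0$, it follows that $u(0)\neq0$. So some entry of $Tu$ vanishes at $0$ to order at most $\deg\det T$. Hence $P(x,F)$ vanishes to order at most $\deg\det T+k-1\le N(\delta+Nd)$.
\end{proof}

\begin{corollary}\label{cor:heights}
\begin{enumerate}
\item The relations within given moderate degree bounds have a basis over $K$ of moderate height. The same holds for $I_D$ if $D$ is moderate.
\item Let $L\supset K$ be a number field, and let $Q_0,\dots,Q_m\in L[x,Y]$, $m\le n$, have moderate degree and height. If the $Q_i(x,F)$ are linearly dependent over $C[x]$, then a dependence of least degree has moderate degree and can be chosen over $L$ with moderate height.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $F^{(j)}=q^{-j}A_jF$, where $A_0=I$ and $A_{j+1}=qA_j'+A_jA-jq'A_j$. So the Taylor coefficients of $F$ up to a moderate order have moderate height. The same then holds for $Q(x,F)$ whenever $Q$ has moderate degree and height. Now (1) follows from Lemmas~\ref{lem:zero}, \ref{lem:cramer}, and~\ref{lem:x_degree}.

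In (2), the $Q_i$ and the independent relations $P_j$ of Lemma~\ref{lem:x_degree} are linearly dependent over $C(x)$. Cramer's rule gives a dependence of moderate degree, and it involves some $Q_i$. Lemmas~\ref{lem:zero} and~\ref{lem:cramer} then give the field of definition and the height.
\end{proof}

\subsection{Consequences of the toric envelope}\label{sub:envelope}

\begin{lemma}\label{lem:HD}
For every $D\ge1$, the space $I_D$ generates in $C[Y,1/\det Y]$ the vanishing ideal of an algebraic group $H_D\supset G$. If $D=(4n)^{3n^2}$, then $G$ contains every unipotent element of $H_D$.
\end{lemma}

\begin{proof}
Let $g$ be an invertible matrix over a $C$-algebra, and extend the scalars of $\mathcal W$ to this algebra. Then $g$ is a zero of $I_D$ if and only if $\mu(g)\in\mathcal W$. Right translations by $G$ act linearly on $\mu(Y)$ and preserve $\mathcal W$. So this condition is equivalent to $\mu(gG)\subset\mathcal W$, that is, to $\rho(g)\mathcal W\subset\mathcal W$. Thus $I_D$ defines the stabilizer group scheme of $\mathcal W$, which is reduced by Cartier's theorem.

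By~\cite[Theorem~3.1]{AMP}, there is a torus $T$ such that $TG$ is an algebraic group defined by equations of degree at most $D=(4n)^{3n^2}$. Hence $H_D\subset TG$. The variety $TG/G$ is homogeneous under $T$, so every morphism from $\mathbb{A}^1$ to it is constant. Therefore $G$ contains every unipotent one-parameter subgroup of $TG$.
\end{proof}

\begin{lemma}\label{lem:subspaces}
Let $H=H_D$ with $D=(4n)^{3n^2}$. There are distinct subspaces $W_1,\dots,W_m\subset C^n$, with $m\le n$, such that:
\begin{enumerate}
\item they have bases of moderate height over a field $L\supset K$ of moderate degree;
\item $H$ permutes them;
\item the identity component of $H_0=\{g\in H^\circ\mid \det(g|_{W_l})=1\text{ for all }l\}$ is contained in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A\subset\Mat_n(C)$ be the unital algebra generated by $\Lie H$, let $\mathcal N$ be its radical, and let $V_j=\mathcal N^jC^n$. The $\mathcal A$-modules $V_j/V_{j+1}$ are semisimple. We take for the $W_l$ the preimages in $V_j$ of their isotypic components, for all $j$. Since $H$ normalizes $\mathcal A$, (2) holds.

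By Lemma~\ref{lem:HD}, $\Lie H$ is the common kernel of the differentials at the identity of the elements of $I_D$. The algebra $\mathcal A$ is spanned by products of at most $n^2$ elements of a basis of $\Lie H$, and $\mathcal N$ is the kernel of the form $\tr(ab)$ on $\mathcal A$. By Corollary~\ref{cor:heights} and Lemma~\ref{lem:cramer}, these spaces, the $V_j$, and the center of $\mathcal A/\mathcal N$ have bases over $K$ of moderate height. The center is isomorphic to $C^r$ with $r\le n$. Some combination $b$ of its basis with coefficients in $\{0,\dots,n^2\}$ has $r$ distinct eigenvalues. The isotypic components are the eigenspaces of $b$. So (1) holds for the field generated over $K$ by these eigenvalues, whose degree is at most $\kappa\,n!$.

By the Levi decomposition, $H^\circ=UH_sT$, where $U$ is the unipotent radical, $H_s$ is semisimple, and $T$ is a torus centralizing $H_s$. The group $UH_s$ is generated by unipotent elements, so it lies in $G\cap H_0$. The torus $T$ acts by scalars on each isotypic component, and faithfully on their direct sum. By descending induction on $j$, every element of $H_0$ has determinant $1$ on each isotypic component. Hence $T\cap H_0$ is finite and $H_0^\circ=UH_s$.
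\end{proof}

\subsection{Bound for relations among divisors}\label{sub:jacobian}
In this subsection $L$ is a number field of moderate degree. The polynomial $\Phi\in L[x,w]$ is absolutely irreducible, of moderate total degree $\delta$ and moderate height, and $e=\deg_w\Phi$ satisfies $1\le e\le n$. We let $X$ be the smooth projective model of $\Phi=0$, and assume that $x\colon X\to\mathbb{P}^1$ is unramified outside $S$. By the Hurwitz formula, the genus $g$ of $X$ is at most $nd$. We put $\Ht(\infty)=0$.

Let $J$ be the Jacobian of $X$, let $h_F(J)$ be its stable Faltings height, and let $\hat h$ be the N\'eron--Tate height attached to $\Theta+[-1]^*\Theta$. We use the following published results. The first is stated in a weaker form than the explicit inequalities of the sources.

\begin{theorem}\label{thm:cited}
Suppose that $g\ge1$ and $X(L)\ne\emptyset$.
\begin{enumerate}
\item \textup{(Gaudron--R\'emond~\cite{GR14,GR25}, Bosser--Gaudron~\cite{BoG}.)} There is an effective absolute constant $c_0$ such that, with $\Omega=\max(2,[L:\Q],h_F(J))^{(2g)^{c_0}}$, the torsion subgroup of $J(L)$ has order at most $\Omega$, and every nontorsion point of $J(L)$ has $\hat h\ge1/\Omega$.
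\item \textup{(Masser~\cite[Theorem~A]{Ma}.)} Let $\Omega\ge1$ have these two properties, and let $m$ points of $J(L)$ have $\hat h\le b$, where $b\ge1$. Then the group of linear relations among these points is generated by vectors with entries of absolute value at most $m^{m-1}\Omega\,(b\Omega)^{(m-1)/2}$.
\end{enumerate}
\end{theorem}

To apply this theorem we need moderate bounds for $h_F(J)$ and for $\hat h$. Estimates of this kind appear in~\cite{Re,Ja}, but they grow too quickly with the genus or with the branch locus for our purpose. We give direct proofs.

\begin{lemma}\label{lem:faltings}
If $g\ge1$, then $h_F(J)$ has a moderate upper bound.
\end{lemma}

\begin{proof}
Choose $2g-1$ moderate positive integers that are not roots of $\Res_w(\Phi,\Phi_w)$ and that exceed by at least $1$ the absolute values of all conjugates of the roots of $q$. Choose a point of $X$ over each of them. A nonzero holomorphic differential has only $2g-2$ zeros. So we can select $g$ of these points, $P_i=(x_i,w_i)$, such that the functionals $\lambda_i(\xi)=(\xi/dx)(P_i)$ on $H^0(X,\Omega^1)$ are independent. The numbers $x_i$, $w_i$, and $\Phi_w(P_i)\ne0$ have moderate height.

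Pass to a number field over which the $P_i$ are rational and $X$ has a regular semistable model $\mathcal X$. Up to a normalization term $O(g)$, the height $h_F(J)$ is the normalized Arakelov degree of $\det H^0(\mathcal X,\omega_{\mathcal X})$ with its $L^2$ metrics. Computing this degree with the linear form $\lambda_1\wedge\dots\wedge\lambda_g$ gives
\[
h_F(J)\le O(g)+\sum_{i=1}^g\sum_v n_v\log\|\lambda_i\|_v,
\]
where the $n_v$ are the weights in the definition of the height.

At an infinite place, the unit disc about $x_i$ lifts isomorphically to $X$. The mean value inequality gives $\|\lambda_i\|_v\le1$.

At a finite place, scale $\Phi$ so that its Gauss norm is $1$. Its homogenization defines a flat plane curve $\mathcal Y$ over the local ring $O_v$. By adjunction, the sections of $\omega_{\mathcal Y}$ are the forms $\Psi\,dx/\Phi_w$ with $\Psi\in O_v[x,w]$ of degree at most $\delta-3$. Blowing up closed points of $\mathcal X$ yields a regular model $\mathcal X'$ with a proper birational morphism $\pi\colon\mathcal X'\to\mathcal Y$~\cite[Section~9.2]{Liu}. Sections of $\omega_{\mathcal X}$ pull back to sections of $\omega_{\mathcal X'}$, and the trace map $\pi_*\omega_{\mathcal X'}\to\omega_{\mathcal Y}$ is generically the identity. So every section of $\omega_{\mathcal X}$ has the form above. In terms of the unscaled $\Phi$, this means that
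\[
\|\lambda_i\|_v\le|\Phi|_v\,\max(1,|x_i|_v,|w_i|_v)^{\delta}\,|\Phi_w(P_i)|_v^{-1}.
\]
Summing over $v$ and $i$ proves the lemma.
\end{proof}

For a divisor $\mathcal D$, let $\iota(\mathcal D)\in J(C)\otimes\Q$ be the class of $\mathcal D-\frac{\deg\mathcal D}{e}(x)_\infty$. Write $\|\cdot\|=\hat h^{1/2}$.

\begin{lemma}\label{lem:NT}
If $g\ge1$, $P\in X(C)$, and $\alpha=x(P)$ has moderate height, then $\|\iota(P)\|$ is moderate.
\end{lemma}

\begin{proof}
We let an integer $k$ tend to infinity. In this proof only, the constants in $O(\cdot)$ and $o(\cdot)$ may depend on $\Phi$ and $P$; they disappear in the limit. The numbers $b_1,b_2,b_3$ below are moderate and independent of $k$.

The class $\Theta+[-1]^*\Theta$ has degree $2g$ on $X$. Comparing Weil heights on $X$, we get
\begin{equation}\label{eq:weil}
\|\iota(Q)\|^2\le(2g+1)\Ht(x(Q))+O(1)\qquad\text{for all }Q\in X(C).
\end{equation}

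Expand $x$ and $w$ at $P$ in a local parameter $\tau$ that is a root of $t$. The equation relating $t$ and $w$ has moderate degree and height. The explicit Eisenstein theorem of Bilu and Borichev~\cite[Section~6]{BiB} shows that the coefficient of $\tau^j$ in $w$, for $j\ge0$, has $v$-adic absolute value at most $A'_vA_v^j$. Here $A'_v,A_v\ge1$ are almost all equal to $1$. For an equation of height $h'$ and of degree at most $\delta$ in $t$, one has $\sum_v n_v\log A_v\le3eh'+3e\log(\delta e)+7e^2$, which is moderate.

Let $\mathcal B=(e-1)(w)_\infty$. The $ek$ functions $x^jw^i$, with $0\le j<k$ and $0\le i<e$, are independent sections of $k(x)_\infty+\mathcal B$. Vanishing of a linear combination $f$ of these sections to order $ek-1$ at $P$ amounts to $ek-1$ linear equations. By the preceding paragraph, the tuple of all entries of their matrix has height at most $b_1k+o(k)$. By Cramer's rule there is a solution $f\ne0$ of height at most $eb_1k^2+o(k^2)$. Write
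\[
\operatorname{div}f+k(x)_\infty+\mathcal B=(ek-1)P+\mathcal B_k.
\]
Then $\mathcal B_k$ is effective, of moderate degree $b_2=\deg\mathcal B+1$.

If a point $Q$ of $\mathcal B_k$ is not a pole of $x$ or $w$, then $x(Q)$ is a root of the nonzero polynomial $\Res_w(\Phi,f)$. So every point $Q$ of $\mathcal B_k$ satisfies $\Ht(x(Q))\le b_3k^2+o(k^2)$. Since $(ek-1)\iota(P)=\iota(\mathcal B)-\iota(\mathcal B_k)$, inequality~\eqref{eq:weil} gives
\[
(ek-1)\|\iota(P)\|\le b_2\sqrt{(2g+1)b_3}\;k+o(k).
\]
Divide by $k$ and pass to the limit.
\end{proof}

\begin{proposition}\label{prop:divisors}
Suppose that $X$ has an $L$-rational point $P_0$ over $\infty$. Let $\mathcal D_1,\dots,\mathcal D_m$ be effective $L$-rational divisors of moderate degree, with $m$ polynomially bounded. Suppose that the $x$-coordinates of their points have moderate height. Then the vectors $\kk\in\Z^m$ for which $\sum k_i\mathcal D_i$ is principal form a moderate lattice.
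\end{proposition}

\begin{proof}
By Lemma~\ref{lem:NT}, the classes of $\mathcal D_i-(\deg\mathcal D_i)P_0$ have moderate N\'eron--Tate height. By Lemma~\ref{lem:faltings} and the bound $g\le nd$, the number $\Omega$ in Theorem~\ref{thm:cited} is moderate. Hence the relations among these classes form a moderate lattice. (If $g=0$, this lattice is $\Z^m$.) It remains to impose $\sum k_i\deg\mathcal D_i=0$ and apply Corollary~\ref{cor:kernel}.
\end{proof}

\subsection{Bound for multiplicative relations}\label{sub:exp}
We write $z^{\kk}=z_1^{k_1}\cdots z_r^{k_r}$.

\begin{proposition}\label{prop:exp}
Let $L\supset K$ have moderate degree. Let $z_1,\dots,z_r$, with $r\le n$, be nonzero values at $F$ of polynomials in $L[Y]$ of degree at most $n^2$ and moderate height. Suppose that
\[
\mathcal F=C(x,\,z_1'/z_1,\dots,z_r'/z_r)
\]
has degree $e\le n$ over $C(x)$. Then $\{\kk\in\Z^r\mid z^{\kk}\in\mathcal F\}$ is a moderate lattice.
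\end{proposition}

\begin{proof}
Let $X$ be the smooth projective curve with function field $\mathcal F$, let $g$ be its genus, and let $S_X$ be the preimage of $S$. By Lemma~\ref{lem:PV}, outside $S_X$ the map $x$ is unramified and the $z_i$ expand as power series. So outside $S_X$ the differential $\eta_i=dz_i/z_i$ has only simple poles, with positive integer residues. Put
\[
\mathcal D_i=\sum_{P\notin S_X}(\res_P\eta_i)\,P.
\]

\step{Claim 1.} \emph{After an extension of $L$ of moderate degree, $X$ has a model as in Section~\ref{sub:jacobian}, and the $\mathcal D_i$ and all points of $S_X$ are $L$-rational. The points of $\mathcal D_i$ have $x$-coordinates of moderate height.}

Some combination $w$ of the $z_i'/z_i$ with coefficients in $\{0,\dots,n^2\}$ generates $\mathcal F$. We have $w=Q_1(x,F)/Q_0(x,F)$, where $Q_0,Q_1\in L[x,Y]$ have moderate degree and height. Apply Corollary~\ref{cor:heights}(2) to the products $Q_1^jQ_0^{e-j}$. It shows that the minimal polynomial $\Phi\in L[x,w]$ of $w$ has moderate degree and height. The same argument applies to each $z_i'/z_i$. The points of $\mathcal D_i$ are poles of this function, so they lie over roots of the leading coefficient of its minimal polynomial.

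Since $z_i'/z_i$ and $w$ belong to $L((x))$, we have $z_i'/z_i\in L(x,w)$, so $\mathcal D_i$ is $L$-rational. The points of $S_X$ become rational over an extension of degree at most $(n(d+1))!$.

\step{Claim 2.} \emph{At $P\in S_X$ we have
\[
\eta_i=\bigl(\varphi_{iP}+\varepsilon_{iP}+\text{terms of positive valuation}\bigr)\,dt/t,
\]
where the constant $\varepsilon_{iP}$ and the coefficients of the polar part $\varphi_{iP}$ have small height. The degree of $\mathcal D_i$ is moderate.}

The expansion of $z_i$ at $P$ is $\Exp(\varphi_{iP})\,t^{\varepsilon_{iP}}$ times a Puiseux series of valuation $0$. Recall that $z_i$ is a polynomial of degree at most $n^2$ in $F$. By Lemma~\ref{lem:exponents}, $\varphi_{iP}$ is a sum of at most $n^2$ exponential parts, so Lemma~\ref{lem:exp_parts} bounds its coefficients. Likewise, $\varepsilon_{iP}$ is a sum of at most $n^2$ elements of $\mathcal E_{x(P)}$ and a number $j_{iP}\in\frac1{n!}\Z_{\ge0}$. If $e_P$ is the ramification index, then the residue theorem reads
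\[
\deg\mathcal D_i+\sum_{P\in S_X}e_P\,\varepsilon_{iP}=0.
\]
Hence the nonnegative numbers $\deg\mathcal D_i$ and $j_{iP}$ are moderate. In particular, $j_{iP}$ has small height, and the claim follows.

\medskip
Let $\Lambda_1$ be the group of all $(\kk,\mathbf l)\in\Z^r\times\Z^{S_X}$ such that
\[
\sum_i k_i\mathcal D_i+\sum_{P\in S_X}l_PP=\operatorname{div}f
\]
for some $f\in\mathcal F^*$. By Proposition~\ref{prop:divisors}, $\Lambda_1$ is a moderate lattice. By Hilbert's Theorem~90 we may take $f\in L(x,w)$. Put
\[
u=z^{\kk}/f,\qquad \xi=du/u=a\,dx.
\]
The differential $\xi$ depends additively on $(\kk,\mathbf l)$ and is regular outside $S_X$. It is holomorphic on $X$ if and only if
\[
\sum_ik_i\varphi_{iP}=0\quad\text{and}\quad e_P\sum_ik_i\varepsilon_{iP}=l_P\qquad\text{for all }P\in S_X.
\]
By Claim~2 and Corollary~\ref{cor:kernel}, these equations define a moderate lattice $\Lambda_2\subset\Lambda_1$. Let $\Lambda_3\subset\Lambda_2$ be defined by $\xi=0$. The lattice in the statement is the projection of $\Lambda_3$ to $\Z^r$, so it suffices to show that $\Lambda_3$ is moderate.

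Write $a=\sum a_jx^j\in L[[x]]$. A holomorphic $\xi$ vanishes if and only if $a_j=0$ for all $j\le 2g$. By Corollary~\ref{cor:kernel}, it remains to show that these $a_j$ have small height for every moderate vector of $\Lambda_2$. Fix such a vector and an index $j\le2g$.

\step{Claim 3.} \emph{The element $u$ is a unit of $R$.}

Let $\mathcal O$ be the integral closure of $C[x,1/q]$ in $\mathcal F$. It is finite and unramified over $C[x,1/q]$, hence stable under $d/dx$, and it contains $a$. So $\mathcal Ou\subset E$ is a finitely generated $C[x,1/q]$-module stable under $d/dx$. It follows that $\{b\in R\mid b\,\mathcal Ou\subset R\}$ is a nonzero differential ideal. By Lemma~\ref{lem:PV} it contains $1$, so $u\in R$. The same argument applies to $1/u$.

\step{Claim 4.} \emph{The contribution of the finite places to $\Ht(a_j)$ is small.}

Let $v$ be a place of $L$ over a prime $p$, extended to $C$. Let $M_v\ge1$ be the largest absolute value of a coefficient of $q/q(0)$ or $A/q(0)$. By the product formula, the weighted sum of the $\log M_v$ over all places is at most $h$. The coefficient of $x^i$ in $A/q$ has absolute value at most $M_v^{i+1}$. By induction, the coefficients of $x^i$ in $F$ and in $F^{-1}$ have absolute value at most $M_v^i/|i!|_v$. Thus every element of $R$ converges for
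\[
|x|_v<r_v:=p^{-1/(p-1)}M_v^{-1}.
\]

Scale $u$ so that $u(0)=1$. For any radius $\varrho<r_v$, the Gauss norms of $u$ and $1/u$ are finite by Claim~3. Both are at least $1$ and their product is $1$, so both equal $1$. Hence $a=u'/u$ has Gauss norm at most $1/\varrho$, and
\[
|a_j|_v\,M_v^{-(j+1)}\le p^{(j+1)/(p-1)}.
\]
The left side is the absolute value of an element of $L$. If it exceeds $1$, then it is at least $p^{1/[L:\Q]}$, which forces $p\le p_0:=1+(j+1)[L:\Q]$. So the finite places contribute at most
\[
(j+1)\Bigl(h+\sum_{p\le p_0}\frac{\log p}{p-1}\Bigr)=(j+1)\bigl(h+O(\log p_0)\bigr),
\]
by Mertens' estimate. This is small because $p_0$ is moderate.

\step{Claim 5.} \emph{At every infinite place, $|a_j|_v$ is moderate.}

Our hypotheses are invariant under conjugation, so we may use the given embedding into $\mathbb{C}$. Choose $0<\epsilon<1$, with $1/\epsilon$ moderate, so that the roots of $q$ have absolute values between $\epsilon$ and $1/\epsilon$ and distinct roots are at distance at least $\epsilon$. Take the square $|\Re x|,|\Im x|\le2/\epsilon$. For each pair of distinct roots, cut the square by a horizontal or vertical line that separates them and stays at distance at least $\epsilon/(4d)$ from all roots. Such a line exists because the real or the imaginary parts of the two roots differ by at least $\epsilon/2$.

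The resulting grid $\Sigma$ has a polynomially bounded number of vertices and edges. Its length is moderate, and $A/q$ has moderate norm on it. Each face of $\Sigma$ on the Riemann sphere is a disc containing at most one point of $S$. So the preimage $\Sigma_X$ of $\Sigma$ cuts $X(\mathbb{C})$ into discs. Consequently there are simple cycles $\gamma_1,\dots,\gamma_{2g}$ in $\Sigma_X$ that form a basis of $H_1(X(\mathbb{C}),\Q)$. Their intersection numbers are bounded by the number of vertices of $\Sigma_X$. By Cramer's rule, the inverse of their intersection matrix has moderate entries. The bilinear relations therefore give
\begin{equation}\label{eq:bilinear}
\|\xi\|_2^2:=\int_{X(\mathbb{C})}\Re\xi\wedge\Im\xi=\sum_{l,l'}c_{ll'}\int_{\gamma_l}\Re\xi\int_{\gamma_{l'}}\Im\xi
\end{equation}
with moderate $|c_{ll'}|$.

We first bound the real periods. Continuation along $\gamma_l$, joined to the base point by a path, multiplies $z_i$ by a constant $\lambda_i$ and replaces $F$ by $FM$ for some $M\in\GL_n(\mathbb{C})$. So $\lambda_i$ is an eigenvalue of the substitution $Y\mapsto YM$ on polynomials of degree at most $n^2$. Hence it is a product of at most $n^2$ eigenvalues of $M$. The matrix $M$ is conjugate to the transport matrix of~\eqref{eq:system} along $x(\gamma_l)$. Gronwall's inequality, applied in both directions, gives
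\[
\bigl|\log|\lambda_i|\bigr|\le n^2\int_{x(\gamma_l)}\|A/q\|\,|dx|.
\]
Since $f$ is single-valued on $X$, we conclude that $\int_{\gamma_l}\Re\xi=\sum_ik_i\log|\lambda_i|$ has moderate absolute value.

Next, the discs of radius $\epsilon/(4d)$ centered on $\Sigma$ lift isomorphically to $X$. By the mean value inequality, $|a|\le(4d/\epsilon)\|\xi\|_2$ on $\Sigma_X$. So the imaginary periods are at most a moderate multiple of $\|\xi\|_2$. Now~\eqref{eq:bilinear} shows that $\|\xi\|_2$ is moderate. Finally, integrating $|a|^2$ over the disc $|x|<\epsilon$ gives
\[
\pi\,|a_j|^2\,\epsilon^{2j+2}/(j+1)\le\|\xi\|_2^2,
\]
which proves the claim.

\medskip
By Claims~4 and~5, $a_j$ has small height.
\end{proof}

\section{Proof of Theorem~\ref{thm:degree}}\label{sec:pf1}

\begin{proof}
Take $H$, $H_0$, $L$, and $W_1,\dots,W_m$ from Lemma~\ref{lem:subspaces}. On the stabilizer of $W_l$, define the character $\chi_l(g)=\det(g|_{W_l})$. It is given by a polynomial of degree at most $n$. Let $G_l$ be the stabilizer of $W_l$ in $G$, and let $G_*=\bigcap_lG_l$. These subgroups have indices at most $n$ and $n!$, respectively.

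Choose a Pl\"ucker vector $w_l$ of $W_l$ over $L$ of moderate height. Let $y_l$ be a nonzero coordinate of $(\bigwedge^{\dim W_l}F)w_l$. An element $g\in G$ with $gW_l=W_{l'}$ sends this vector to a constant multiple of the corresponding vector for $l'$. So we can use the same coordinate throughout each $G$-orbit, and then
\[
g(y_l)\in C^*y_{l'},\qquad\text{and}\qquad g(y_l)=\chi_l(g)\,y_l\quad\text{for }g\in G_l.
\]
The fixed field of $G^\circ$ is the algebraic closure of $C(x)$ in $E$. Therefore
\[
\Lambda:=\{\kk\in\Z^m\mid\chi^{\kk}=1\text{ on }G^\circ\}=\{\kk\in\Z^m\mid y^{\kk}\text{ is algebraic over }C(x)\}.
\]
This lattice is stable under the permutation action of $G$ on $\Z^m$.

\step{Claim 1.} \emph{The space $\Lambda\otimes\Q$ is spanned by a set $\mathcal K\subset\Lambda$ of moderate vectors $\kk$ such that $\chi^{\kk}=1$ on $G_*$.}

The orthogonal projection of $\Q^m$ onto $\Lambda\otimes\Q$ commutes with $G$. So it sends the $j$-th standard basis vector to a vector fixed by $G_j$. It follows that $\Lambda\otimes\Q$ is spanned by the lattices of fixed vectors $\Lambda^{G_1},\dots,\Lambda^{G_m}$.

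Fix $j$, and let $z_1,\dots,z_r$ be the products of the $y_l$ over the orbits of $G_j$. The monomials in the $z_i$ are exactly the $y^{\kk}$ with $\kk$ fixed by $G_j$. The field $\mathcal F$ generated over $C(x)$ by the $z_i'/z_i$ is fixed by $G_j$, so it has degree at most $n$. By Proposition~\ref{prop:exp}, the $G_j$-fixed vectors $\kk$ with $y^{\kk}\in\mathcal F$ form a moderate lattice. For these vectors $y^{\kk}$ is fixed by $G_*$, so $\chi^{\kk}=1$ on $G_*$.

This lattice has finite index in $\Lambda^{G_j}$. Indeed, for $\kk\in\Lambda^{G_j}$ the element $y^{\kk}$ is algebraic over $\mathcal F$, and its logarithmic derivative lies in $\mathcal F$. So its norm to $\mathcal F$ is a constant multiple of a positive power of $y^{\kk}$. This proves the claim.

\step{Claim 2.} \emph{The degree of $G$ is moderate.}

Consider the group
\[
\widetilde G=\{g\in H\mid gW_l=W_l\text{ for all }l,\ \ \chi^{\kk}(g)=1\text{ for all }\kk\in\mathcal K\}.
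\]
It contains $G_*$. After clearing negative powers, it is defined in $\GL_n(C)$ by equations of moderate degree in $n^2$ variables. Hence its degree is moderate.

Let $\chi=(\chi_1,\dots,\chi_m)$. The torus $\chi(\widetilde G^\circ)$ is annihilated by $\mathcal K$, and so by $\Lambda$. Thus it is contained in $\chi(G^\circ)$. By Lemma~\ref{lem:subspaces}(3), the kernels of $\chi$ on $\widetilde G^\circ$ and on $G^\circ$ both have identity component $H_0^\circ$. Therefore $\dim\widetilde G=\dim G$, and $G_*$ is a union of components of $\widetilde G$. It follows that $\deg G\le n!\deg G_*\le n!\deg\widetilde G$.

\step{Claim 3.} \emph{The remaining assertions of the theorem hold with a moderate bound.}

Put $D=\deg G$. Then $G$ can be defined by equations of degree at most $D$, so $H_D=G$. By Lemma~\ref{lem:HD}, $I_D$ generates the ideal of $G$. Let $P_1,\dots,P_r$ be the relations from Lemma~\ref{lem:x_degree}. They have moderate total degree, and the $P_i(0,Y)$ generate the ideal of $G$.

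The first assertion of Lemma~\ref{lem:x_degree} holds in every degree, by the same proof. So any relation $P$ is a $C[[x]]$-combination of polynomials $p(F^{-1}Y)$ with $p$ vanishing on $G$. In particular, $P(0,Y)$ vanishes on $G$. Each such $p$ lies in the ideal generated by $I_D$. Hence $P$ lies in the ideal generated by the $P_i$ in $C((x))[Y,1/\det Y]$. Ideal membership descends along field extensions, so the $P_i$ generate the Picard--Vessiot ideal.

It follows that $Z$ is an irreducible component of the zero set of the $P_i$ in $\mathbb{A}^{1+n^2}$. So $\deg Z$ is moderate. Finally, by Corollary~\ref{cor:heights}(1), we may replace the $P_i$ by a basis over $K$, of moderate height, of all relations within the same degree bounds.

\medskip
The argument has a bounded number of stages, and each changes the constant in the word ``moderate'' effectively. This gives the constant $c$.
\end{proof}

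\section{Proof of Theorem~\ref{thm:algorithm}}\label{sec:pf2}

\begin{proof}
The numbers $\kappa$, $n$, $d$, and $h$ are bounded by a polynomial in $s$, also after the initial shift of $x$. So in Algorithm~\ref{alg} we can take $D=2^{s^{O(1)}}$, and then $N$ and $M$ are $2^{s^{O(1)}}$ as well. By Lemma~\ref{lem:zero}, step~(3) computes exactly the space of relations over $K$ of total degree at most $D$. The value at $x=0$ of any relation vanishes on $G$, as noted in Section~\ref{sec:pf1}. By Theorem~\ref{thm:degree}, the output is correct.

For the complexity, represent the elements of $K$ by rational $\kappa\times\kappa$ matrices. The truncation of $F$ is the unique solution of a linear system. The truncations of the monomials in $x$ and $F$ are read off from iterated products of Toeplitz matrices. Step~(3) is the computation of a kernel. Thus the algorithm consists of a bounded number of rounds of linear algebra over $\Q$, on instances of bit size $2^{s^{O(1)}}$.

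Iterated products, inverses, ranks, and kernel bases of rational matrices are computed by logspace-uniform Boolean circuits of polynomial size and polylogarithmic depth~\cite{BGH,Co}. So the output is computed by uniform circuits of size $2^{s^{O(1)}}$ and depth $s^{O(1)}$. Such circuits can be evaluated in work space $s^{O(1)}$~\cite{Bo}, and hence in time $2^{s^{O(1)}}$.

Since the output generates the ideal of $G$, one more kernel computation gives $\Lie G$. A solution $Fu$, $u\in C^n$, is algebraic if and only if $G^\circ$ fixes $u$, that is, $(\Lie G)u=0$. All solutions are Liouvillian if and only if $\Lie G$ is solvable~\cite[Section~1.5]{PS}. By Cartan's criterion, this holds if and only if $\tr(a[b,b'])=0$ for all $a,b,b'$ in a basis of $\Lie G$. Each of these tasks adds a bounded number of rounds of linear algebra.
\end{proof}

\end{document}
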